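\documentclass[prl,aps,twocolumn]{revtex4}
\usepackage{amsmath,amssymb,bm}
\newcommand{\bs}{\boldsymbol}
\newcommand{\kB}{k_{\rm B}}
\newcommand{\ldB}{\lambda_{\rm T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\wick}[1]{{:}\,#1\,{:}}

\begin{document}
\title{Deriving the critical thermodynamics of a two-dimensional Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Starting from the many-body Hamiltonian of a two-dimensional Bose gas with a weak, soft repulsion of strength $g$, we prove its equation of state in the thermodynamic limit, throughout the fluctuation region of the superfluid transition. The pressure is the sum of explicit terms and of $g$ times a universal function, with an error smaller than $g$ by a power of $g$. Earlier rigorous results either did not resolve this function or were confined to a finite box. We deduce the phase space density, and we justify the scale-invariant formula used in experiments to obtain the entropy. We also derive an identity that gives the local density fluctuations in terms of the pressure and the density. It implies a parameter-free sum rule, which published Monte Carlo data satisfy to $3\%$.
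\end{abstract}

\maketitle

The equation of state (EoS) of a quantum fluid is fixed by its Hamiltonian, but it can seldom be derived from it close to a phase transition. Perturbation theory fails there, however weak the interaction. One usually replaces the fluid by a classical field and solves the latter numerically. This leaves open the size of the error made in the replacement, in a regime where the correlation length can be infinite.

The two-dimensional (2D) Bose gas is a natural place to address this question. Its interactions are described by a dimensionless number $g$, often written $\tilde g$. At temperature $T$, its Berezinskii--Kosterlitz--Thouless (BKT) transition \cite{BKT} lies inside a fluctuation region, whose width in chemical potential $\mu$ is of order $g\kB T$. In this region critical fluctuations contribute a term of order $g$ to the reduced pressure ${\cal P}=P\ldB^2/\kB T$, where $\ldB$ is the thermal wavelength. They contribute a term of order one to the phase space density ${\cal D}=n\ldB^2$. A theory of the fluctuation region must therefore give ${\cal P}$ with an error much smaller than $g$.

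Yefsah \emph{et al.} \cite{Yefsah} measured ${\cal P}$ and ${\cal D}$, inferred the entropy per particle ${\cal S}$ by assuming scale invariance, and obtained the density fluctuations from a separate time-of-flight experiment. Related measurements are reported in \cite{Hung,Desbuquois}. The data agree with the universal EoS that Prokof'ev and Svistunov proposed and computed with a classical field \cite{PRS,PS}. They also agree with truncated renormalization group calculations, recently extended to strong coupling \cite{FRG}. Neither method comes with an error bound. The best two-sided bounds in the thermodynamic limit are due to Deuchert, Mayer and Seiringer \cite{DMS}. They hold for general repulsive potentials, but near the transition they leave an uncertainty $g\ln(1/g)\ln\ln(1/g)$ in the reduced free energy, which exceeds the critical term. A sharper one-sided bound is known well below the transition \cite{HJ}. Another line of work derives the classical field from the quantum gas, including its correlation functions \cite{LNR,FKSS,Liang}. There the system has a fixed size in units of $\ldB/\sqrt g$, and the range of the interaction is much larger than $\ldB$.

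In this Letter we determine ${\cal P}$ with an error $O(g^{1+\kappa})$, $\kappa>0$. The volume is sent to infinity first, and the range of the interaction can be much smaller than both $\ldB$ and the distance between particles. To our knowledge this is the first proof of the EoS in the fluctuation region. We then obtain ${\cal D}$ and ${\cal S}$, without assuming scale invariance. Finally we show that the density fluctuations are an explicit function of ${\cal P}$, ${\cal D}$ and $\mu/\kB T$. All proofs are given in the Auxiliary Material.

We use units such that $\hbar=m=\kB=T=1$, so that $\ldB^2=2\pi$. The Hamiltonian is
\begin{equation}
H=\sum_i\frac{\bs p_i^2}{2}+g\sum_{i<j}v(\bs r_i-\bs r_j),\qquad v=u*u ,
\label{eq:H}
\end{equation}
where $*$ denotes convolution and $u(\bs r)=\epsilon^{-2}U(r/\epsilon)$. The profile $U$ is any bounded, radially non-increasing probability density on the plane with a finite second moment. Thus $v$ has range $\epsilon$ and $\int v=1$; a Gaussian is an example. The pressure is the usual infinite-volume limit \cite{Ruelle}, which we take on square tori. We parametrize the chemical potential by
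\begin{equation}
x=\frac{\mu}{\kB T}=g\,(y+2\ell),\qquad \ell=\frac{1}{2\pi}\ln\frac1g .
\label{eq:y}
\end{equation}
The fluctuation region corresponds to $y$ of order one. Simulations place the transition at $y_{\rm c}=0.82\,(1)$ \cite{PRS}.

We begin with the pressure. Let $\phi$ be the complex Gaussian field on a torus $\Lambda$ with spectrum $e^{-\delta^2\omega_p}/\omega_p$, where $\omega_p=1+p^2/2$. The pressure of the classical $|\phi|^4$ theory is
\begin{equation}
\Psi(\alpha)=\lim_{|\Lambda|\to\infty}\lim_{\delta\to0}
\frac{1}{|\Lambda|}\ln\E\, e^{-\int\wick{\frac12|\phi|^4+\alpha|\phi|^2}} ,
\label{eq:Psi}
\end{equation}
where $\E$ is the Gaussian average and the colons denote Wick ordering. This function depends neither on $g$ nor on $v$. We also need the one-body density matrix of the ideal gas at chemical potential $-g$,
\[
G(\bs r)=\sum_{j\ge1}\frac{e^{-jg-r^2/2j}}{2\pi j}.
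\]
With $M=1+x/g$, we set
\begin{equation}
\begin{split}
\alpha&=G(0)+\textstyle\int vG-M,\\
{\cal E}&=\tfrac12\big[G(0)^2+\textstyle\int vG^2\big]-MG(0).
\end{split}
\label{eq:alpha}
\end{equation}

\emph{Theorem.} The limit (\ref{eq:Psi}) exists and is convex in $\alpha$. Let $\kappa=1/500$. There are constants $g_0,K>0$, depending only on $U$, such that
\begin{equation}
\Big|{\cal P}-{\rm Li}_2(e^{-g})-2\pi g\,[\Psi(\alpha)-{\cal E}]\Big|\le Kg^{1+\kappa}
\label{eq:main}
\end{equation}
whenever $g<g_0$, $g^\kappa\le\epsilon\le1$ and $|y|\le g^{-\kappa}$.

The proof has two parts. We first enclose the quantum pressure between those of two classical fields, using coherent states. This idea goes back to Berezin and Lieb \cite{BL}, and we use it in the relative entropy form of \cite{LNR,Liang}. We then show that the two classical pressures nearly coincide. For this we use the Bou\'e--Dupuis formula \cite{BD}, which was brought to field theory by Barashkov and Gubinelli \cite{BG}. The main point is that a trial function for one field can be smoothed into a trial function for the other without raising its quartic energy. All remaining errors are bounded per unit area. The argument needs no decay of correlations, and so it applies on both sides of the transition and at the transition itself.

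For a short-range potential the shape of $v$ drops out. Setting $\Phi(y)=\Psi(-1-y)-1/2\pi$, we find
\begin{equation}
{\cal P}=\frac{\pi^2}{6}+2\pi g\left[\ell^2+\ell y+\Phi(y)\right],
\label{eq:P}
\end{equation}
with an error $O[g^{1+\kappa}+g\epsilon^2(\ell+|y|)]$. The right-hand side depends only on $\mu/\kB T$ and $g$, which proves scale invariance to this accuracy. From now on we keep $y$ bounded and take $\epsilon=g^a$ with $\kappa/2<a<\kappa$. The error in (\ref{eq:P}) is then $O(g^{1+\kappa})$, and $n\epsilon^2\to0$.

The phase space density follows by convexity. As $g\to0$,
\begin{equation}
{\cal D}-\ln(1/g)\longrightarrow2\pi\Phi'(y)
\label{eq:D}
\end{equation}
wherever $\Phi$ is differentiable, that is, for all $y$ outside a set that is at most countable. This set is expected to be empty for a BKT transition. Equation (\ref{eq:D}) is the universal EoS proposed in \cite{PS}, where it is written in terms of $\theta=2n-\mu/g\to2\Phi'-y$.

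For the entropy we add a regularity assumption, $r|U'|+r^2|U''|\le{\rm const}\times U$, which holds for instance for $U\propto(1+r^2)^{-3}$. We then obtain
\begin{equation}
\frac{\cal S}{\kB}=2\frac{\cal P}{\cal D}-x+O(g^{1+\kappa/2}).
\label{eq:S}
\end{equation}
Without its last term, this is the relation that was deduced from exact scale invariance in \cite{Yefsah}. The violation of that relation is thus negligible compared with the contribution of $\Phi$ to it.

We now consider the density fluctuations. Let $\rho_2(\bs r)$ be the pair density. As in \cite{Yefsah}, we define ${\cal F}$ through the interaction energy, $\int v\rho_2={\cal F}n^2$. A Gaussian field has ${\cal F}=2$, and a gas with frozen density has ${\cal F}=1$. For every $y$ we find
\begin{equation}
\frac{g}{4\pi}{\cal F}{\cal D}^2=\frac{\pi^2}{6}-{\cal P}+x(1+{\cal D})-\frac{g{\cal D}}{\pi},
\label{eq:F}
\end{equation}
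with an error $O(g^{1+\kappa/2}\ell)$. The interaction energy is in general a derivative of the pressure with respect to $g$. Equation (\ref{eq:F}) contains neither a derivative nor the function $\Phi$. In the weak-coupling limit, the values of ${\cal P}$ and ${\cal D}$ at a single point therefore determine the interaction energy, or equivalently Tan's contact.

We have not found Eq.~(\ref{eq:F}) in the literature, and it can be tested against existing data. Let $Q=(2-{\cal F})n^2$ be the square of the quasicondensate density. In the limit $g\to0$, Eqs.~(\ref{eq:P}) and (\ref{eq:F}) give
\begin{equation}
Q-\frac{\theta^2}{2}-\frac{\theta}{\pi}=2\Phi(y)-\frac{y^2}{2}.
\label{eq:Q}
\end{equation}
Together with (\ref{eq:D}), this yields the sum rule
\begin{equation}
\left[Q-\frac{\theta^2}{2}-\frac{\theta}{\pi}\right]_{y_1}^{y_2}=\int_{y_1}^{y_2}\theta\,dy .
\label{eq:sum}
\end{equation}
The functions $\theta$ and $Q$ were tabulated as separate universal functions in \cite{PS}. Table~\ref{tab} shows that these data obey (\ref{eq:sum}) to $3\%$ or better on both sides of the transition.

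\begin{table}[tbp]
\caption{The two sides of Eq.~(\ref{eq:sum}), evaluated from Table~I of \cite{PS}. The integral uses the three-point Simpson rule. The end points are the tabulated values of $y-y_{\rm c}$ closest to those shown.}
\label{tab}
\begin{ruledtabular}
\begin{tabular}{ccc}
Interval of $y-y_{\rm c}$ & Left side & Right side\\ \hline
$[-4,-2]$ & 3.93 & 3.94\\
$[-2,-1]$ & 0.804 & 0.804\\
$[-1,-0.5]$ & 0.227 & 0.224\\
$[-0.5,0]$ & 0.345 & 0.335\\
$[0,2]$ & 4.59 & 4.62\\
$[2,4]$ & 9.23 & 9.11
\end{tabular}
\end{ruledtabular}
\end{table}

Equation (\ref{eq:Q}) also gives $\Phi$ from the same data without any integration. At the transition $\theta\approx1.07$ and $Q\approx1.33$, hence $\Phi(y_{\rm c})\approx0.38$. For $g=0.1$ our formulas then give ${\cal P}\approx2.16$, ${\cal S}\approx0.37\,\kB$ and ${\cal F}\approx1.2$. At the last tabulated point, $x\approx0.55$, they give ${\cal S}\approx0.07\,\kB$, to be compared with the value $0.06\,(1)\,\kB$ measured for $x>0.5$ \cite{Yefsah}. These numbers are illustrations and are not part of the theorem. They rely on the usual identification of (\ref{eq:Psi}) with the continuum limit of the lattice model of \cite{PS}. Moreover our exponent $\kappa$, which we have not optimized, is too small to provide an error bar at $g=0.1$. Deviations from classical field predictions for the contact have been observed at moderate coupling \cite{Zou}.

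In conclusion, we have derived from the quantum Hamiltonian the pressure, the phase space density and the entropy of an infinite 2D Bose gas in its fluctuation region, and we have related its density fluctuations to the first two. Our proof concerns the weak potentials (\ref{eq:H}). It does not cover hard discs, for which \cite{DMS} remains the best result near the transition, nor the reduction from three to two dimensions. It also does not establish the existence of the BKT transition.

\clearpage
\centerline{\Large\textbf{Auxiliary material}}
\vskip 5mm

\paragraph{Conventions and tools.}
The symbol $\lesssim$ denotes an inequality up to a constant that depends at most on $U$, and never on the volume. Tori have side at least 1, and kernels are periodized. A covariance $C(\bs r)$ and its spectrum are related by $C(\bs r)=|\Lambda|^{-1}\sum_p\hat C_pe^{i\bs p\cdot\bs r}$. Besides the Gibbs variational principle and the existence of the quantum pressure \cite{Ruelle}, we use three known results.

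(a) The relative entropy $S(\cdot|\cdot)$ does not increase under a quantum channel, in particular under a measurement or a state preparation \cite{Lindblad}.

(b) The $L^q$ norm ($q<\infty$) of a polynomial in Gaussian variables is bounded by its $L^2$ norm, times a constant that depends only on $q$ and on the degree \cite{Nelson}.

(c) Let $B=(B_p)$ be independent complex Brownian motions with $\E|B_p(t)|^2=t$. If $F$ is bounded below and $F(B(1))$ is square integrable, then \cite{BD,BG}
\begin{multline}
-\ln\E\,e^{-F(B(1))}=\inf_h\E\Big[F\Big(B(1)+\int_0^1h\,dt\Big)\\
+\sum_p\int_0^1|h_p|^2dt\Big],
\label{eq:BD}
\end{multline}
where $h$ runs over the progressively measurable processes.

\paragraph{Comparing two classical fields.}
Let $\delta\le1/10$ and $A\ge1$. A \emph{$(\delta,A)$-model} with parameters $\eta\in[1/4,2]$ and $\alpha$ consists of:

(i) a complex Gaussian field $Y$ with an even spectrum $\hat C_p\ge0$, such that $|\hat C_p-1/\omega_p|\le\delta^2$ for all $\bs p$ and $C(0)\le A$;

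(ii) an even probability measure $u$, possibly a point mass, with $\int r^2u\le\delta^2$;

(iii) an even real measure $k$ with $\int k=\alpha$, $\int|k|\le A$ and $\int r|k|\le A\delta$.

Its energy and its pressure are
\begin{equation}
\begin{split}
V(\phi)&=\wick{\frac\eta2\int(u*|\phi|^2)^2+\int\bar\phi\;k*\phi}\,,\\
\Pi&=|\Lambda|^{-1}\ln\E\,e^{-V(Y)},
\end{split}
\label{eq:model}
\end{equation}
with Wick ordering relative to $C$. The functional $V$ is bounded below, since its quadratic part is bounded by a multiple of $\int|\phi|^2=\int u*|\phi|^2$. Also $\Pi\ge0$, since $\E V(Y)=0$.

\emph{Lemma.} Two $(\delta,A)$-models on the same torus with the same $\eta$ and $\alpha$ satisfy $|\Pi_1-\Pi_2|\lesssim A^3\delta^{1/8}$.

\emph{Proof.} We build both fields from the same Brownian motions, $Y_i=|\Lambda|^{-1/2}\sum_p\hat C_{i,p}^{1/2}B_p(1)e^{i\bs p\cdot\bs r}$. By (\ref{eq:BD}), $-\Pi_i$ is the infimum over $h$ of
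\[
{\cal L}_i(h)=|\Lambda|^{-1}\E V_i(Y_i+Z)+I(h).
\]
Here $I(h)=|\Lambda|^{-1}\E\sum_p\int|h_p|^2dt$, and $Z$ is obtained from $Y_i$ by replacing $B_p(1)$ with $\int h_p\,dt$. Since ${\cal L}_1(0)=0$, we need only consider $h$ with ${\cal L}_1(h)\le1$. For each such $h$ we construct $h'$ with ${\cal L}_2(h')-{\cal L}_1(h)\lesssim A^3\delta^{1/8}$. The lemma then follows by symmetry. We write
\[
\|F\|_q^q=|\Lambda|^{-1}\E\int|F|^q,\qquad [F]_i=(u_i*|F|^2)^{1/2}.
\]

\emph{Step 1: a priori bounds.} We drop the index 1 in this step. The quartic term has four factors $\bar\phi(\bs r)\phi(\bs r)\bar\phi(\bs r')\phi(\bs r')$. For a subset $S$ of these factors, let $Y^S$ be their product evaluated at $\phi=Y$. Then
\begin{multline}
V(Y+Z)=V(Y)+\frac\eta2\int[Z]^4+\frac\eta2\sum_S\int T_S\\
+\int\bar Z\,k*Z+2\,{\rm Re}\int\bar Y\,k*Z,
\label{eq:expand}
\end{multline}
where $1\le|S|\le3$ and
\[
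T_S(\bs z)=\iint u(\bs z-\bs r)u(\bs z-\bs r')\,\wick{Y^S}\,Z^{S^c}d^2r\,d^2r' .
\]
Let $N_S(\bs z)$ be the $L^2$ norm of $\wick{Y^S}$ for the weight $u(\bs z-\bs r)u(\bs z-\bs r')$. Wick's theorem and Jensen's inequality give $\|N_S\|_6\lesssim A^{|S|/2}$. If both factors at one point belong to $S^c$, then $\wick{Y^S}$ does not depend on that point. The Cauchy--Schwarz inequality therefore gives in all cases
\begin{equation}
|T_S|\le N_S\,[Z]^{4-|S|}.
\label{eq:CS}
\end{equation}
The same bound holds, with one bracket per factor, if the factors of $S^c$ carry different functions.

Set $b=\|[Z]\|_4$, so that $\|Z\|_2=\|[Z]\|_2\le b$. From (\ref{eq:expand}), (\ref{eq:CS}) and ${\cal L}_1(h)\le1$ we get
\[
b^4+I(h)\lesssim1+\sum_{j=1}^3A^{j/2}b^{4-j}.
\]
(That $b$ is finite follows from Young's inequality applied before averaging.) Hence $b\lesssim A^{1/2}$ and $I(h)\lesssim A^2$. By (i), $\hat C_p|1-e^{i\bs p\cdot\bs r}|^2\le2r^2+4\delta^2$, and therefore
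\begin{equation}
\|Z(\cdot+\bs r)-Z\|_2\lesssim A\,(r+\delta).
\label{eq:shift}
\end{equation}

\emph{Step 2: the new trial function.} Fix an even probability density with a finite second moment, whose Fourier transform vanishes outside the unit disc. The square of a suitable Schwartz function will do. Let $J$ be its dilation to the length $R=\delta^{3/8}$. We define
\[
h'_p=\hat J_p\,\hat u_{1,p}\,(\hat C_{1,p}/\hat C_{2,p})^{1/2}h_p
\]
for $p\le1/R$, and $h'_p=0$ otherwise. In model 2 this produces the shift $Z'=J*u_1*Z$. By (i), $I(h')\le[1+O(\delta^2/R^2)]I(h)$. Three applications of Jensen's inequality give
\begin{equation}
\int[Z']_2^4\le\int|Z'|^4\le\int(J*[Z]_1^2)^2\le\int[Z]_1^4 .
\label{eq:Jensen}
\end{equation}
The quartic energy thus does not increase. Moreover $\|Z'\|_4\le b$, and $Z'$ also obeys (\ref{eq:shift}).

\emph{Step 3: making the mixed terms local.} In $T_S(\bs z)$ for model 1, we replace the factors $Z(\bs r)$, $Z(\bs r')$ one at a time by $Z'(\bs z)$. By (\ref{eq:CS}), each error is at most $N_SD$ times $3-|S|$ factors $[Z]_1$ or $|Z'|$, where
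\[
D(\bs z)^2=\int u_1(\bs z-\bs r)\,|Z(\bs r)-Z'(\bs z)|^2d^2r .
\]
Equation (\ref{eq:shift}) gives $\|D\|_2\lesssim AR$, while $\|D\|_4\le2b$. Hence
\[
\|D\|_3\le\|D\|_2^{1/3}\|D\|_4^{2/3}\lesssim A^{2/3}R^{1/3}.
\]
H\"older's inequality with exponents $(6,3,4,4)$ bounds the mean error per unit area by a multiple of $A^{13/6}R^{1/3}$. The same argument applies to model 2, with $u_2$ and $Z'$ in place of $u_1$ and $Z$. Up to these errors, $T_S$ is the product of
\[
{\cal Y}_i(\bs z)=\iint u_i(\bs z-\bs r)u_i(\bs z-\bs r')\,\wick{Y_i^S}\,d^2r\,d^2r'
\]
with a monomial of degree $4-|S|$ in $Z'(\bs z)$ and $\bar Z'(\bs z)$. This monomial is the same in both models.

\emph{Step 4: comparing the Gaussian factors.} The monomial contains only momenta up to $3/R$. We may thus replace ${\cal Y}_1-{\cal Y}_2$ by its projection $\Delta$ on these momenta. Let $j=|S|$. In Fourier space ${\cal Y}_i$ is a sum of Wick products of $j$ variables $B_p(1)$ or $\bar B_p(1)$, with coefficients $|\Lambda|^{-j/2}f_i\,e^{i\bs q\cdot\bs z}$, where
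\[
f_i=\hat u_{i,q'}\,\hat u_{i,q''}\prod_{l=1}^j\hat C_{i,p_l}^{1/2}.
\]
Here $\bs q'$ and $\bs q''$ are the signed sums of the momenta attached to $\bs r$ and $\bs r'$, and $\bs q=\bs q'+\bs q''$. By Wick's theorem,
\[
\E|\Delta(\bs z)|^2\le j!\,|\Lambda|^{-j}\sum_{\bs p_1,\dots,\bs p_j:\ q\le3/R}|f_1-f_2|^2 .
\]
If all $p_l\le\delta^{-1/2}$, then (i) and (ii) give $f_i=[1+O(\delta)]\prod_l\hat C_{1,p_l}^{1/2}$ for $i=1,2$. These terms contribute $O(\delta^2A^j)$. Otherwise some $p_l$ exceeds $\delta^{-1/2}$, and $\hat C_{i,p_l}\le3\delta$. Given the other momenta, this one takes $O(|\Lambda|/R^2)$ values, so these terms contribute $O(\delta R^{-2}A^{j-1})$. By (b), $\|\Delta\|_4\lesssim A^{j/2}\delta^{1/2}/R$. By H\"older's inequality, the local mixed terms of the two models then differ by $O(A^2\delta^{1/2}/R)$ per unit area.

\emph{Step 5: the quadratic terms.} By (iii) and (\ref{eq:shift}), both $\|k_1*Z-\alpha Z'\|_2$ and $\|k_2*Z'-\alpha Z'\|_2$ are $O(A^2R)$, and $\|Z-Z'\|_2\lesssim AR$. In model $i$, the last line of (\ref{eq:expand}) therefore equals
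\[
\alpha\int|Z'|^2+2\alpha\,{\rm Re}\int\bar Y_iZ'
\]
up to a mean error $O(A^{5/2}R)$ per unit area. The estimate of Step 4, with $j=1$ and without the factors $\hat u$, bounds the difference between $i=1$ and $i=2$ by $O(A^2\delta^{1/2}/R)$.

Collecting all terms,
\[
{\cal L}_2(h')-{\cal L}_1(h)\lesssim A^3(R^{1/3}+\delta^{1/2}/R)=2A^3\delta^{1/8}.\quad\Box
\]

\paragraph{Removing the classical cutoff.}
Let $\Pi^\delta$ be the pressure of the model with $\hat C_p=e^{-\delta^2\omega_p}/\omega_p$ in which $u$ and $k$ are point masses. It satisfies (i)--(iii) with $A\lesssim|\alpha|+\ln(1/\delta)$. So does the model with any cutoff in $[\delta/2,\delta]$. Summing the lemma over dyadic scales shows that $\Pi^\delta$ has a limit $\Psi_\Lambda(\eta,\alpha)$ as $\delta\to0$. It also shows that every $(\delta,A)$-model with $A\ge\ln(1/\delta)$ obeys
\begin{equation}
|\Pi-\Psi_\Lambda(\eta,\alpha)|\lesssim A^3\delta^{1/8}.
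\label{eq:univ}
\end{equation}

The energy density that defines $\Pi^\delta$ is
\[
\tfrac\eta2(|\phi|^4-4c|\phi|^2+2c^2)+\alpha(|\phi|^2-c),
\]
with $c=C(0)\lesssim\ln(1/\delta)$. Minimizing over $|\phi|^2$ gives $\Pi^\delta\lesssim(c+|\alpha|)^2$. With $\delta=(10+|\alpha|)^{-24}$, Eq.~(\ref{eq:univ}) then yields $0\le\Psi_\Lambda\lesssim1+\alpha^2$. The function $\Psi_\Lambda$ is convex in $(\eta,\alpha)$ by H\"older's inequality, so this also bounds its slopes. For $\eta\in[1/2,1]$,
\begin{multline}
|\Psi_\Lambda(\eta,\alpha')-\Psi_\Lambda(1,\alpha)|\lesssim(1+\alpha^2)(1-\eta)\\
+(1+|\alpha|+|\alpha'|)\,|\alpha'-\alpha| .
\label{eq:Lip}
\end{multline}

\paragraph{Rescaling the quantum gas.}
In this paragraph and the next two we measure lengths in units of $g^{-1/2}$, without changing the normalization of the field operator $\psi$. Then $[\psi(\bs r),\psi^\dagger(\bs r')]=g\,\delta(\bs r-\bs r')$, and the normalized kernels $u$ and $v$ have range $\epsilon\sqrt g$. We have $H-\mu N=H_0+W_v(\psi)$, where $H_0=\sum_p\omega_p\psi_p^\dagger\psi_p$ and
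\[
W_w(\phi)=\frac12\iint w(\bs r-\bs r')|\phi(\bs r)|^2|\phi(\bs r')|^2-M\int|\phi|^2 .
\]
Operators such as $W_v(\psi)$ are normally ordered. Let $\Xi$ and $\Xi_0$ be the partition functions of $H-\mu N$ and $H_0$. Then ${\cal P}=2\pi g\lim|\Lambda|^{-1}\ln\Xi$, and the same limit for $\Xi_0$ equals ${\rm Li}_2(e^{-g})$. The Gibbs state $\Gamma_0$ of $H_0$ has the covariance $G$, with spectrum $\gamma(\omega_p)$, where $\gamma(\omega)=g/(e^{g\omega}-1)$. Until the limit is taken, $G$, $\alpha$ and ${\cal E}$ denote their values on the torus. We take $\Lambda$ large enough, at fixed $g$, for momentum sums to be estimated by integrals. The hypotheses of the theorem imply $|M|,|\alpha|\lesssim g^{-\kappa}$ and $G(0)\lesssim\ell$.

We need one algebraic identity. Let ${\cal A}_C$ be the operation of averaging a polynomial over a Gaussian shift of covariance $C$. Wick ordering relative to $C$ is ${\cal A}_C^{-1}$, and ${\cal A}_{\sigma+G'}={\cal A}_\sigma{\cal A}_{G'}$ for any two covariances $\sigma$ and $G'$. Let $w=\eta\,\tilde u*\tilde u$ with $\int\tilde u=1$. Computing ${\cal A}_{G'}W_w$ by Wick's theorem gives
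\begin{equation}
{\cal A}_\sigma^{-1}W_w={\cal A}_{\sigma+G'}^{-1}{\cal A}_{G'}W_w=V+|\Lambda|{\cal E}' .
\label{eq:reorder}
\end{equation}
Here $V$ is the energy (\ref{eq:model}) with covariance $\sigma+G'$ and kernel $\tilde u$, and
\begin{equation}
\begin{split}
k(\bs r)&=w(\bs r)G'(\bs r)+[\eta G'(0)-M]\,\delta(\bs r),\\
{\cal E}'&=\tfrac12\big[\eta G'(0)^2+\textstyle\int wG'^2\big]-MG'(0).
\end{split}
\label{eq:kE}
\end{equation}

\paragraph{Bounding the pressure from below.}
The free state is a mixture of coherent states, $\Gamma_0=\E|Y\rangle\langle Y|$, where $Y$ has covariance $G$. We take the trial state $\Gamma=\E[f(Y)|Y\rangle\langle Y|]$, with the bounded weight $f=e^{-W_v}/\E e^{-W_v}$. By (a), $S(\Gamma|\Gamma_0)\le\E[f\ln f]$. The variational principle gives
\[
\ln(\Xi/\Xi_0)\ge-\E[fW_v]-\E[f\ln f]=\ln\E\,e^{-W_v(Y)} .
\]
We apply (\ref{eq:reorder}) with $\sigma=0$ and $G'=G$. Since $0\le1/\omega-\gamma(\omega)\le g/2$, we obtain a model with parameters $(1,\alpha)$, in which $\delta$ and $A$ can be taken to be multiples of $\sqrt g$ and $g^{-\kappa}$. By (\ref{eq:univ}),
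\begin{equation}
|\Lambda|^{-1}\ln(\Xi/\Xi_0)\ge\Psi_\Lambda(1,\alpha)-{\cal E}-O(g^\kappa).
\label{eq:lower}
\end{equation}

\paragraph{Bounding the pressure from above.}
We first smooth the field operator. Let $\chi$ be the uniform probability density on a disc of radius $d=g^{1/2+5\kappa}$. We set $u_-(r)=u(r+d)$, $w=u_-*u_-$ and $\eta=\int w$. Since $u$ is non-increasing, $u_-\le u$ and $\chi*u_-\le u$. Hence $w\le v$ and $\chi*w*\chi\le v$. Moreover
\begin{equation}
\int(v-w)=1-\eta\le4\pi d\int_0^\infty\! u\,dr\lesssim\frac{d}{\epsilon\sqrt g}\le g^{4\kappa}.
\label{eq:eta}
\end{equation}

Let $\psi_\chi=\chi*\psi$. For any state vector, the squared norm of its image by $\psi_\chi(\bs r)\psi_\chi(\bs r')$ is at most the $\chi\otimes\chi$ average of the same quantity for $\psi(\bs r)\psi(\bs r')$. The quartic part of $W_w(\psi_\chi)$ is therefore bounded above by that of $W_v(\psi)$. It follows that
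\[
H-\mu N\ge H_0'+W_w(\psi_\chi),
\]
where $H_0'$ is the free Hamiltonian with $\omega_p'=\omega_p-M(1-\hat\chi_p^2)$. We denote its Gibbs state and partition function by $\Gamma_0'$ and $\Xi_0'$. Since $0\le1-\hat\chi_p^2\le d^2p^2$,
\begin{equation}
|\omega_p'-\omega_p|\le|M|d^2p^2\lesssim g^{1+9\kappa}\omega_p .
\label{eq:omega}
\end{equation}
Let $\Gamma$ now be the exact Gibbs state. Writing $\ln\Xi$ as its entropy minus its energy, we get
\begin{equation}
\ln(\Xi/\Xi_0')\le-S(\Gamma|\Gamma_0')-\langle W_w(\psi_\chi)\rangle_\Gamma .
\label{eq:gibbs}
\end{equation}

Next we restrict $\psi_\chi$ to the modes $p\le p_{\max}$. At fixed $\Lambda$ this changes the last term by an amount that vanishes as $p_{\max}\to\infty$. Indeed the operators converge strongly at fixed $N$ and are bounded by a multiple of $(N+1)^2$. This bound has a finite average in $\Gamma$, because $\hat v\ge0$ and $\int v=1$ make $H$ grow quadratically with $N$.

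We measure these modes in the coherent state basis. Let $\nu$ and $\nu_0$ be the resulting (Husimi) distributions for $\Gamma$ and $\Gamma_0'$, and let $\phi$ be the measured field convolved with $\chi$. The moments of $\nu$ are the anti-normally ordered moments of $\Gamma$. The last average in (\ref{eq:gibbs}) thus equals $\int{\cal A}_\sigma^{-1}W_w(\phi)\,d\nu$, with $\hat\sigma_p=g\hat\chi_p^2$. Under $\nu_0$ the field $\phi$ is Gaussian with covariance $C=\sigma+G'$, where $\hat G'_p=\hat\chi_p^2\gamma(\omega_p')$. Both spectra are set to zero for $p>p_{\max}$. By (a), $S(\Gamma|\Gamma_0')\ge S(\nu|\nu_0)$. The classical variational principle and (\ref{eq:reorder}) then give
\begin{equation}
|\Lambda|^{-1}\ln(\Xi/\Xi_0')\le\Pi-{\cal E}'+o(1)
\label{eq:upper}
\end{equation}
as $p_{\max}\to\infty$. Here $\Pi$ is the pressure of the model (\ref{eq:kE}), with $\tilde u=u_-/\sqrt\eta$ and $\alpha'=\int k$.

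We check conditions (i)--(iii) for this model. We have $0\le\gamma(\omega)+g-1/\omega\le g$. For $p\le p_{\max}$ this gives
\[
\Big|\hat C_p-\frac1{\omega_p}\Big|\le g+\Big|\frac1{\omega'_p}-\frac1{\omega_p}\Big|+\frac{1-\hat\chi_p^2}{\omega_p}\lesssim g ,
\]
and the same bound holds for $p>p_{\max}$ when $p_{\max}$ is large. Also $\sigma(0)\le g/(\pi d^2)\le g^{-10\kappa}$ and $G'(0)\lesssim\ell$. The second moments of $\tilde u$ and $w$ are $O(g)$. We can thus take for $\delta$ and $A$ multiples of $\sqrt g$ and $g^{-10\kappa}$. By (\ref{eq:univ}),
\begin{equation}
|\Pi-\Psi_\Lambda(\eta,\alpha')|\lesssim g^{1/16-30\kappa}\le g^\kappa .
\label{eq:Pi}
\end{equation}

It remains to remove the primes, in the limit $p_{\max}\to\infty$. We use (\ref{eq:omega}) and the bounds
\[
\int p^2\gamma(\omega_p/2)\,d^2p\lesssim\frac1g,\qquad
\Big|\frac{d\gamma}{d\omega}\Big|\lesssim\frac{e^{-g\omega/2}}{\omega^2}.
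\]
Since $\partial\ln\Xi_0/\partial\omega_p=-\gamma(\omega_p)$, they give
\begin{align*}
|\Lambda|^{-1}|\ln(\Xi_0'/\Xi_0)|&\lesssim|M|d^2/g\lesssim g^{9\kappa},\\
\sup|G'-G|&\lesssim d^2/g+g\ell\lesssim g^{10\kappa}.
\end{align*}
Comparing (\ref{eq:kE}) with (\ref{eq:alpha}) and using (\ref{eq:eta}), we find
\[
|\alpha'-\alpha|\lesssim g^{4\kappa}\ell,\qquad|{\cal E}'-{\cal E}|\lesssim g^{4\kappa}\ell^2 .
\]
By (\ref{eq:Lip}), $|\Psi_\Lambda(\eta,\alpha')-\Psi_\Lambda(1,\alpha)|\lesssim g^{2\kappa}$. We insert these estimates and (\ref{eq:Pi}) in (\ref{eq:upper}), and combine the result with (\ref{eq:lower}). For all large $\Lambda$,
\begin{equation}
\big||\Lambda|^{-1}\ln(\Xi/\Xi_0)+{\cal E}-\Psi_\Lambda(1,\alpha)\big|\lesssim g^\kappa .
\label{eq:finite}
\end{equation}

\paragraph{Taking the thermodynamic and short-range limits.}
As $|\Lambda|\to\infty$, the first two terms of (\ref{eq:finite}) converge, and so does $\alpha$. By (\ref{eq:Lip}) we may replace $\alpha$ by its limit. The upper and lower limits of $\Psi_\Lambda(1,\alpha)$ therefore differ by $O(g^\kappa)$. These limits do not involve $g$, and any given $\alpha$ is reached for arbitrarily small $g$ by adjusting $\mu$. They thus coincide, which proves the existence of (\ref{eq:Psi}). Equation (\ref{eq:finite}) now gives (\ref{eq:main}), and the theorem is proved.

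We return to the units of the main text. The series for $G$ gives $G(0)=\ell+O(g)$ and $0\le G(0)-G(\bs r)\le\pi r^2/24$. Since $M=1+y+2\ell$,
\begin{align*}
\alpha&=-1-y+O(\epsilon^2),\\
-{\cal E}&=\ell^2+\ell y+\ell+O(\epsilon^2\ell).
\end{align*}
Together with ${\rm Li}_2(e^{-g})=\pi^2/6-2\pi g\ell-g+O(g^2)$ and (\ref{eq:Lip}), this yields (\ref{eq:P}).

\paragraph{Differentiating the equation of state.}
An asymptotic formula cannot be differentiated directly, so we use the Gibbs state at $(\mu,1,g,v)$ as a trial state at other parameters $(\mu',T',g',v')$. This gives
\begin{multline}
P'\ge P+n(\mu'-\mu)+s(T'-1)\\
-\frac12\int(g'v'-gv)\rho_2 ,
\label{eq:tangent}
\end{multline}
where $s$ is the entropy per unit area. The inequality holds in finite volume, and hence for any accumulation point of the averages in the thermodynamic limit. We now have $y$ bounded and $\epsilon=g^a$, and constants may depend on $a$ and on the bound for $y$. For small $g$, Eq.~(\ref{eq:P}) keeps its error $O(g^{1+\kappa})$ when $g$ or $\epsilon$ is changed by a factor between $1/2$ and $2$.

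\emph{Density.} Taking $\mu'=\mu+gt$ in (\ref{eq:tangent}) gives
\[
(n-\ell)\,t\le\Phi(y+t)-\Phi(y)+O(g^\kappa).
\]
For $t=\pm1$ this shows that $n-\ell$ is bounded. Letting $g\to0$ and then $t\to0^\pm$ proves (\ref{eq:D}).

\emph{Density fluctuations.} We take $g'=g(1+t)$ and adjust $\mu'$ so that $y$ is unchanged. Then $\ell'=\ell-\ln(1+t)/2\pi$, while $\Phi(y)$ does not vary. From (\ref{eq:y}) and (\ref{eq:P}),
\begin{align*}
\mu'-\mu&=t\,(\mu-g/\pi)+O(gt^2),\\
P'-P&=t\Big(P-\frac\pi{12}-\frac\mu{2\pi}\Big)+O(g\ell t^2+g^{1+\kappa}).
\end{align*}
Inserting these in (\ref{eq:tangent}) with $t=\pm g^{\kappa/2}$, we obtain
\[
P-\frac\pi{12}-\frac\mu{2\pi}=n\Big(\mu-\frac g\pi\Big)-\frac g2{\cal F}n^2+O(g^{1+\kappa/2}\ell).
\]
Multiplying by $2\pi$ gives (\ref{eq:F}). If we substitute (\ref{eq:P}) and $n=\ell+(\theta+y)/2$, all the terms containing $\ell$ cancel, and (\ref{eq:Q}) remains with an error $O(g^{\kappa/2}\ell)$. Since $\Phi$ is convex, the right-hand side of (\ref{eq:Q}) is a primitive of $2\Phi'-y$. This proves (\ref{eq:sum}). We also note that $Q$ is bounded, so that $\int v\rho_2=O(\ell^2)$.

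\emph{Entropy.} Let $u_t$ and $v_t$ be the kernels of range $\epsilon e^t$. The additional assumption on $U$ gives $|\partial_tu_t|+|\partial_t^2u_t|\lesssim u_t$, and hence $u_t\lesssim u$ for $|t|\le1$. It follows that $|\partial_tv_t|+|\partial_t^2v_t|\lesssim v$. There is therefore a number $\zeta$ such that
\[
\int(v_t-v)\rho_2=\zeta t+O(\ell^2t^2).
\]
By (\ref{eq:P}), replacing $v$ by $v_t$ at fixed $\mu$ and $T$ changes the pressure by $O(g^{1+\kappa})$ for small $t$. Equation (\ref{eq:tangent}) with $t=\pm g^{\kappa/2}/\ell$ then gives $|\zeta|\lesssim g^{\kappa/2}\ell$.

On the other hand, a dilation of the Hamiltonian (\ref{eq:H}) shows that the pressure at $(e^{-2t}\mu,e^{-2t},g,v_t)$ is exactly $e^{-4t}P$. We insert this in (\ref{eq:tangent}) and let $t\to0^\pm$. The result is
\[
2P=s+\mu n+g\zeta/4 .
\]
Dividing by $n=\ell+O(1)$ proves (\ref{eq:S}).

\end{document}
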